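\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Disj}{\mathsf{Disj}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\newcommand{\paragraphA}[1]{\vspace{0.125cm}\noindent{\bf #1}}

\title{The Cost of Privacy in Multi-Party Peer-to-Peer Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $k$ players hold $n$ bits each, they can compute any Boolean function of their inputs by exchanging $O(kn)$ bits over peer-to-peer links. We study how much more they must pay if no coalition of $t$ players may learn anything beyond the output.

We prove that privacy multiplies the cost by at least the size of the coalition: for every $t$, almost every function requires $\Omega(t\cdot kn)$ bits of communication. For thresholds bounded away from $k/2$, the lower bounds previously known to us are of order $kn+tk$, and functions with linear-size shallow circuits have protocols of nearly linear cost on long inputs. The communication complexity of private computation therefore depends on the computational complexity of the function. We also prove that almost every function requires $\Omega(t\cdot kn)$ random bits. This is tight when $n\ge\log k$ and polynomially many helpers are available.

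In the other direction, we show that the cost stays polynomial up to an almost linear threshold. For every constant $\epsilon>0$, every function has a three-round, perfectly $t$-private protocol with communication polynomial in $kn$, provided that $t\le k/2^{(\log kn)^\epsilon}$. For one-bit inputs this raises the threshold $O(\log k)$ of Beaver, Feigenbaum, Kilian and Rogaway (CRYPTO 1990) to $k^{1-o(1)}$.
\end{abstract}

\section{Introduction}

In the peer-to-peer, number-in-hand setting, each of $k$ players holds an $n$-bit input, and every two players share a link. We write $N=kn$ for the total length of the input. Ros\'en and Urrutia~\cite{RU} introduced a model for this setting in which information theoretic arguments can be carried out. They proved that the Disjointness function $\Disj_k^n$ requires $\Omega(N)$ bits of communication when $n=\Omega(k)$. No Boolean function requires more, since all inputs can be sent to one player.

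The main obstacle to such lower bounds is the existence of {\em private} protocols. For $t<k/2$, any function can be computed so that no $t$ players, pooling what they have seen, learn more than their inputs and the output imply~\cite{BGW,CCD}. These protocols raise a question of their own. A private protocol cannot gather the input in one place, so its cost is no longer bounded by $N$. What is the cost? The general protocols of~\cite{BGW,CCD} pay for every gate of a circuit, which is exponential in $N$ for most functions. Ishai and Kushilevitz~\cite{IK} asked whether the communication really depends on the computational complexity of the function. In particular, they asked whether every function can be computed with polynomial communication and a linear threshold $t$, and whether this can be done in a constant number of rounds. The present paper gives new lower and upper bounds for this problem.

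\paragraphA{Lower bounds for private protocols.}
Chor and Kushilevitz~\cite{CK} showed that $t$-private addition takes $\Theta(tk)$ messages. Data, Prabhakaran and Prabhakaran~\cite{DPP} proved bounds for three players that exceed the input length by constant factors. Damg\aa rd, Larsen and Nielsen~\cite{DLN} proved that an overhead of $\Omega(k)$ is necessary at the maximal threshold, $k=2t+1$. Their bound concerns functions with small circuits, and the overhead falls to a constant when $t\le(1/2-\Omega(1))k$. This is in the nature of easy functions. With packed secret sharing~\cite{FY}, a circuit of size $S$ and depth $D$ can be evaluated against $k/4$ players with communication
\begin{equation}\label{eq:DIK}
S\cdot\mathrm{polylog}(kS)+\mathrm{poly}(k,D,\log S)~,
\end{equation}
as shown by Damg\aa rd, Ishai and Kr\o igaard~\cite{DIK}. For such thresholds we know of no earlier lower bound, for any Boolean function, of higher order than $N+tk$.

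\paragraphA{Randomness.}
Kushilevitz, Ostrovsky and Ros\'en~\cite{KOR} converted $1$-private protocols that use few random bits into small circuits. By counting, this gives a linear lower bound for almost all functions when $t=n=1$. Ros\'en and Urrutia~\cite{RU} proved that $\Disj_k^n$ needs $\Omega(n)$ random bits when $t=1$. For larger $t$, the parity of $k$ bits needs $\Omega(t^2)$ random bits~\cite{GIS}, and $O(t^2\log k)$ suffice~\cite{KM}. Players without inputs, called helpers, can lower the cost: with a constant number of helpers for each gate, two random bits suffice to evaluate any circuit $1$-privately~\cite{DO}.

\paragraphA{Protocols for arbitrary functions.}
Beaver, Feigenbaum, Kilian and Rogaway~\cite{BFKR} showed that every function of $k$ one-bit inputs has an $O(\log k)$-private protocol with polynomial communication. Later work~\cite{IK,BIKK} tied the problem to private information retrieval. Very recently, Ball, Podolskii and Prior~\cite{BPP} obtained two-server retrieval with an $N$-bit index, and private simultaneous messages protocols for all functions of $N$ bits, at cost $N^{O(\log N)}$. These two results give quasi-polynomial communication against a single curious party.

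\subsection{Our techniques and contributions}

We prove three results. The players follow the protocol and have unbounded computational power.

First, for all but a $2^{-N}$ fraction of the Boolean functions and for every $t$, every $t$-private protocol communicates
$$\Omega(t\cdot kn)$$
bits (Theorem~\ref{thm:comm}). The bound holds for the expected communication on a uniform input, allows error $1/3$, and does not restrict the number of rounds. If privacy holds only up to statistical distance $\delta\le1/12$, the factor $t$ is replaced by $\min\{t,\,1+\log(1/\delta)/\log k\}$. Take, for example, $t=\lfloor k/4\rfloor$, and let $n$ be a large enough fixed power of $k$. By~\eqref{eq:DIK}, $\Disj_k^n$ then costs $N\cdot\mathrm{polylog}\,N$ bits, whereas almost every function costs $N^{1+\Omega(1)}$. Thus Disjointness, which is as hard as any function when privacy is not required, is polynomially easier than a typical function when it is.

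The proof shows that $\Omega(t)$ different players must each exchange $\Omega(N)$ bits. If only a few players exchange that many, they form a coalition, and by privacy their transcripts can be fixed without knowing the other inputs. What remains is a network of players with short transcripts. The rectangularity property shows that this network has few parameters, too few for it to correlate with a random function. The idea of fixing the view of a powerful party from whom the input is hidden goes back to Abadi, Feigenbaum and Kilian~\cite{AFK}, who considered a single oracle. Here all players are powerful, and the set of players whose views are fixed depends on the run.

Second, for the same fraction of functions and every $t<k/2$, a perfectly $t$-private protocol needs $\Omega(t\cdot kn)$ random bits, even with $2^{\Omega(N)}$ helpers (Theorem~\ref{thm:rand}). The proof builds a coalition one player at a time, so that each new member makes the joint transcript exponentially less likely. When $n\ge\log k$, a matching upper bound holds with $O(N^3)$ helpers (Proposition~\ref{prop:randupper}).

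Third, for every constant $0<\epsilon\le1$ and every
$$t\le k/2^{(\log N)^\epsilon}~,$$
every function has a three-round, perfectly $t$-private protocol with communication $N^{O(1/\epsilon)}$ and no helpers (Theorem~\ref{thm:upper}). For $n\le\mathrm{poly}(k)$ this is a threshold of $k^{1-o(1)}$. The protocol starts from the degree reduction technique of~\cite{BPP}. We give each stage of that technique to a different virtual server, which keeps the queries short. We then amplify privacy in a constant number of layers, each of which nearly squares the {\em logarithm} of the probability of a leak.

Together, the first and third results show that communication does depend on the function, and that up to an almost linear threshold the dependence is polynomial. We do not reach the linear threshold asked for in~\cite{IK}, and our hard functions are not explicit.

\paragraphA{Organization.}
Section~\ref{sec:model} defines the model, and Section~\ref{sec:tools} develops the tools for the lower bounds. Section~\ref{sec:comm} treats communication and Section~\ref{sec:rand} treats randomness. Section~\ref{sec:upper} gives the protocol of polynomial cost, and Section~\ref{sec:concl} lists open problems. The appendix states the standard facts that we use.

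\section{Multi-party private protocols}\label{sec:model}

\paragraphA{Notations.}
Throughout, $k\ge3$, $n\ge1$, and $N=kn$ is larger than a suitable constant. The function to be computed is $f:(\{0,1\}^n)^k\to\{0,1\}$. For a family $(z_i)$ and a set $T$ of indices, $z_T$ is the subfamily indexed by $T$. Logarithms are binary.

\subsection{Definition of the model}

There are $K\ge k$ players. The first $k$ hold $n$-bit inputs. The others are helpers, whose input is the empty string. Helpers are used only for the results of Section~\ref{sec:rand}; in Sections~\ref{sec:comm} and~\ref{sec:upper} we have $K=k$.

Player $i$ has a private tape $R_i$, and all players see a public tape $R^p$. The tapes are independent finite strings of uniform bits. Every two players are joined by a FIFO link in each direction, with arbitrary finite delays. Each player runs a deterministic program that has access to its input and tapes. In one step it sends a bit on a link of its choice, or waits for and reads the next bit on a link of its choice, or halts with an output bit. Every player must halt in every run. A protocol computes $f$ with error $\gamma$ if, on every input $x$, all players output $f(x)$ with probability at least $1-\gamma$.

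The {\em transcript} $\Pi_i$ of player $i$ consists of its output and, for each $j\ne i$, the string that it sends to $j$ and the string that it reads from $j$. Its length $|\Pi_i|$ is the total length of these strings. The {\em communication} of a run is the number of bits sent, which is at least $\frac12\sum_i|\Pi_i|$. A protocol is {\em $d$-random} if in every run the players together read at most $d$ bits of their private tapes. The {\em view} of a set $T$ of players is $(x_T,R_T,R^p,\Pi_T)$.

\begin{definition}
A protocol for $f$ is {\em $(t,\delta)$-private} if the following holds for every set $T$ of at most $t$ players. Whenever $x_T=x'_T$ and $f(x)=f(x')$, the views of $T$ on $x$ and on $x'$ are at statistical distance at most $\delta$. The protocol is {\em $t$-private} if it is $(t,0)$-private.
\end{definition}

\subsection{Comparison to other models}

This is the model of~\cite{RU}, with messages read one bit at a time and with the output included in the transcript. The communication pattern may depend on the inputs and on the tapes. The model contains the usual synchronous protocols, in which the receiver knows when a message is due. If a synchronous protocol conveys information by silence, each silence can be replaced by an explicit symbol. This changes neither privacy nor the number of random bits, so the lower bound of Section~\ref{sec:rand} covers such protocols as well.

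\section{Tools for the study of private protocols}\label{sec:tools}

\subsection{The rectangularity property}

We need a form of the rectangularity property of~\cite{RU} that separates all the players at once, and that applies to tuples of transcripts not known in advance to occur together.

Fix the public tape. Call transcripts $\tau_i$ and $\tau_j$ of two players {\em compatible} if the string that each reads from the other is a prefix of the string that the other sends to it. The {\em solitary run} of player $i$ against $\tau_i$ is the run of its program alone, with its incoming links holding the strings that $\tau_i$ reads. Let $p_i(a,\tau_i)$ be the probability, over $R_i$, that this run on input $a$ halts with transcript exactly $\tau_i$.

\begin{lemma}\label{lem:rect}
Fix the public tape, an input $x$, and a tuple $\tau=(\tau_1,\dots,\tau_K)$. If the $\tau_i$ are pairwise compatible, then the probability that $\Pi_i=\tau_i$ for all $i$ is $\prod_i p_i(x_i,\tau_i)$. Otherwise it is $0$.
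\end{lemma}

\begin{proof}
Fix the private tapes as well. If the protocol produces $\tau$, then the $\tau_i$ are pairwise compatible and each solitary run produces its $\tau_i$.

Conversely, assume these two conditions. We show by induction on time that the steps of each player in the joint run form an initial segment of its solitary run. Only a reading step needs an argument. Suppose that player $i$ reads its $l$-th bit from player $j$. In the solitary run this step returns the $l$-th bit that $\tau_i$ reads from $j$. By compatibility this is the $l$-th bit that $\tau_j$ sends to $i$, and by the induction hypothesis it is the bit that $j$ actually sent. This completes the induction. Since all players halt in the joint run, they complete their solitary runs, and the protocol produces $\tau$.

The solitary runs depend on independent tapes, and the lemma follows.
\end{proof}

\subsection{Sets of small width}

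Lemma~\ref{lem:rect} leads to the following class of functions. Let $T$ be a proper subset of the players, and let $y=(y_i)_{i\notin T}$ range over the inputs of the other players. Denote by $m\ge N-|T|n$ the length of $y$.

\begin{definition}
A real function $g(y)$ has {\em width $W$} if there are sets $\Sigma_i$ of size at most $W$, relations $E_{ij}\subseteq\Sigma_i\times\Sigma_j$, and real weights $w_i(a,\sigma)$, such that
$$g(y)=\sum_{(\sigma_i)_{i\notin T}}\ \prod_{i\notin T}w_i(y_i,\sigma_i)~,$$
where the sum is over the tuples with $(\sigma_i,\sigma_j)\in E_{ij}$ for all $i<j$ outside $T$. A set has width $W$ if it equals $\{y: g(y)>z\}$ for such a function $g$ and a real number $z$.
\end{definition}

Note that the set of all $y$ has width $W$ for every $W\ge1$.

\begin{definition}\label{def:hard}
The function $f$ is {\em hard for $K$ players} if, for every proper subset $T$, every $x_T$, every integer $W\ge1$, and every set $Y$ of width $W$,
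$$2^{-m}\,\Big|\sum_{y\in Y}(-1)^{f(x_T,y)}\Big|\ \le\ \eta(m,W):=4K\sqrt{\frac{N\,W(W+2^n)}{2^m}}~.$$
\end{definition}

\begin{lemma}\label{lem:hard}
For every $K\ge k$, all but a $2^{-N}$ fraction of the functions are hard for $K$ players.
\end{lemma}

\begin{proof}
Fix $T$, $x_T$ and $W$, and put $\Lambda=K^2NW(W+2^n)$. We count the sets of width $W$. By adding elements of weight zero, we may take $\Sigma_i=\{1,\dots,W\}$. There are at most $2^{K^2W^2}$ choices of the relations. For each choice, the values $g(y)-z$ are $2^m$ polynomials of degree at most $K$ in the weights and $z$, that is, in at most $2K2^nW$ variables. By Proposition~\ref{prop:warren}, the logarithm of the number of sets is at most
$$K^2W^2+2K2^nW\,(N+\log K+5)\le2\Lambda~.$$

Choose $f$ uniformly at random. By Hoeffding's inequality, a fixed set violates Definition~\ref{def:hard} with probability at most $2\exp(-\eta(m,W)^2\,2^m/2)=2e^{-8\Lambda}$. There are at most $2^{K+N}\le2^\Lambda$ pairs $(T,x_T)$. A violation of width $W$ therefore has probability at most $2^{3\Lambda+1}e^{-8\Lambda}\le2^{-\Lambda}\le2^{-2NW}$. The sum over all $W\ge1$ is at most $2^{-N}$.
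\end{proof}

\section{Communication complexity of private protocols}\label{sec:comm}

In this section $K=k$. Call a transcript {\em light} if its length is at most $N/400$. A player is {\em heavy} in a run if its transcript is not light.

A player has at most $2^{N/20}$ light transcripts. To see this, give a string of length $l$ the weight $2^{-8l}$. All strings together have weight $(1-2^{-7})^{-1}<2^{0.012}$. A transcript consists of one bit and fewer than $2k$ strings, so the number of light transcripts is at most
$$2\cdot2^{8N/400}\cdot2^{0.024k}\le2^{N/20}~.$$
We put $W=\lfloor2^{N/20}\rfloor$.

Run the protocol on a uniform input $X$, and let $O$ be the output of player $1$. Let $H$ be the random set consisting of player $1$ and all heavy players. The next lemma says that the runs in which $H$ is a given small set contribute almost nothing to the success of the protocol.

\begin{lemma}\label{lem:oneset}
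Let $f$ be hard for $k$ players, and consider a $(t,\delta)$-private protocol for $f$. Let $T$ be a proper subset of the players with $1\in T$ and $|T|\le t$, and let $m=N-|T|n$. Then
$$\Exp\big[(-1)^{O+f(X)}\cdot\mathbf 1_{H=T}\big]\le\delta+2\eta(m,W)~.$$
\end{lemma}

\begin{proof}
We prove the bound conditioned on an arbitrary value $x_T$, and write $f(y)$ for $f(x_T,y)$. For a value $\omega$ of $(R^p,\Pi_T)$, define the following probabilities on input $(x_T,y)$:
$$P_y(\omega)=\Pr[(R^p,\Pi_T)=\omega]~,\qquad g_\omega(y)=\Pr[(R^p,\Pi_T)=\omega\text{ and }H=T]~.$$
Since $1\in T$, the value $\omega$ determines the output of player $1$, which we denote $o(\omega)$. The quantity to be bounded is
\begin{equation}\label{eq:adv}
\sum_\omega(-1)^{o(\omega)}\Exp_y\big[(-1)^{f(y)}g_\omega(y)\big]~.
\end{equation}

We first show that each $g_\omega$ has width $W$. If the transcripts in $\omega$ are not pairwise compatible, or if some player of $T\setminus\{1\}$ is not heavy in $\omega$, then $g_\omega=0$. Otherwise, given $\omega$, the event $H=T$ says that all transcripts outside $T$ are light. Apply Lemma~\ref{lem:rect} with the public tape specified by $\omega$. It shows that, up to a factor independent of $y$, the value $g_\omega(y)$ is the sum of $\prod_{i\notin T}p_i(y_i,\tau_i)$ over all tuples of light transcripts that are compatible with each other and with $\omega$. So we let $\Sigma_i$ be the set of light transcripts of player $i$ compatible with $\omega$, let the relations be compatibility, and absorb the constant factor into the weights of one player.

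We now use privacy to bound all the functions $g_\omega$ at once. For each value $b$ taken by $f(y)$, choose $y^b$ with $f(y^b)=b$. Let $\mu=\sum_bP_{y^b}$, a measure of total mass at most $2$. Since $g_\omega(y)\le P_y(\omega)$, for every $y$ and for $b=f(y)$ we have
$$\sum_\omega\max\{0,\,g_\omega(y)-\mu(\omega)\}\le\sum_\omega\max\{0,\,P_y(\omega)-P_{y^b}(\omega)\}\le\delta~.$$
Hence replacing $g_\omega(y)$ by $\min\{g_\omega(y),\mu(\omega)\}$ changes~\eqref{eq:adv} by at most $\delta$. Moreover,
$$\min\{g_\omega(y),\mu(\omega)\}=\int_0^{\mu(\omega)}\mathbf 1_{g_\omega(y)>z}\,dz~,$$
and each set $\{y:g_\omega(y)>z\}$ has width $W$. As $f$ is hard,
$$\Big|\Exp_y\big[(-1)^{f(y)}\min\{g_\omega(y),\mu(\omega)\}\big]\Big|\le\mu(\omega)\,\eta(m,W)~.$$
Summing over $\omega$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:heavy}
Let $f$ be hard for $k$ players, let $1\le s\le\lceil k/100\rceil$ be an integer, and let $\delta\le k^{-(s-1)}/12$. In every $(s,\delta)$-private protocol that computes $f$ with error $1/3$, with probability at least $1/5$ over a uniform input and the tapes, at least $s$ players are heavy.
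\end{lemma}

\begin{proof}
Let $M$ be the number of sets $T$ with $1\in T$ and $|T|\le s$. Then $M\le k^{s-1}$. Since $s-1\le k/100$ and the binary entropy of $1/100$ is less than $1/12$, also $M\le2^{N/12}$.

We have $s+1\le2k/3$, so each such $T$ has $m-n\ge N/3$. Using $W(W+2^n)\le2W^22^n$, we get
$$\eta(m,W)\le4k\sqrt{2N}\cdot2^{N/20-N/6}~.$$
Correctness and Lemma~\ref{lem:oneset} now give
$$\frac13\le\Exp\big[(-1)^{O+f(X)}\big]\le\Pr[|H|>s]+\frac1{12}+8k\sqrt{2N}\cdot2^{N/12+N/20-N/6}~.$$
The last term equals $8k\sqrt{2N}\cdot2^{-N/30}$, which is below $1/20$ for large $N$. Thus $\Pr[|H|>s]\ge1/5$. When $|H|>s$, at least $s$ players are heavy.
\end{proof}

We can now prove the lower bound on communication.

\begin{theorem}\label{thm:comm}
All but a $2^{-N}$ fraction of the functions $f$ have the following property. For every $1\le t\le k$ and $0\le\delta\le1/12$, every $(t,\delta)$-private protocol that computes $f$ with error $1/3$ has expected communication
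$$\Omega\Big(kn\cdot\min\Big\{t,\ 1+\frac{\log(1/\delta)}{\log k}\Big\}\Big)$$
on a uniform input, with an absolute implied constant. In particular, every $t$-private protocol for $f$ communicates $\Omega(t\cdot kn)$ bits.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:hard} we may assume that $f$ is hard for $k$ players. Apply Lemma~\ref{lem:heavy} with
$$s=\min\Big\{t,\ \Big\lceil\frac k{100}\Big\rceil,\ 1+\Big\lfloor\frac{\log(1/(12\delta))}{\log k}\Big\rfloor\Big\}~,$$
omitting the last term if $\delta=0$. This is within a constant factor of the minimum in the statement. A run with $s$ heavy players communicates at least $sN/800$ bits, so the expectation is at least $sN/4000$.
\end{proof}

\section{Randomness complexity of private protocols}\label{sec:rand}

As is customary for randomness complexity, in this section protocols have no error and are perfectly private. We assume that $1\le t<k/2$, and we allow helpers, with $k\le K\le2^{N/30}$. Fixing the public tape preserves both correctness and perfect privacy, so we assume that it is fixed. We write $\Pr_x$ for probabilities on input $x$.

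\subsection{The lower bound}

\begin{lemma}\label{lem:step}
Let $f$ be hard for $K$ players, and consider a $t$-private protocol for $f$. Let $|T|<t$, and let $x$ and $\omega$ satisfy $\Pr_x[\Pi_T=\omega]>0$. Then there are a player $i\notin T$, an input $x'$, and a value $\omega'$ such that
$$0<\Pr\nolimits_{x'}[\Pi_{T\cup\{i\}}=\omega']\le2^{-N/8}\cdot\Pr\nolimits_x[\Pi_T=\omega]~.$$
\end{lemma}

\begin{proof}
Let $Y=\{y:f(x_T,y)=f(x)\}$. By privacy, the event $\Pi_T=\omega$ has the same probability on all inputs $(x_T,y)$ with $y\in Y$. For $i\notin T$ and an input $a$ of player $i$, let $\Sigma_i(a)$ be the set of transcripts of player $i$ that occur together with $\omega$ on some input $(x_T,y)$ with $y\in Y$ and $y_i=a$.

We claim that some $\Sigma_i(a)$ has more than $2^{N/8}$ elements. Suppose not. Then $\Sigma_i=\bigcup_a\Sigma_i(a)$ has size at most $W=\lfloor2^{n+N/8}\rfloor$. Let $g(y)$ be the number of pairwise compatible tuples $(\sigma_i)_{i\notin T}$ with $\sigma_i\in\Sigma_i(y_i)$. This function has width $W$, and we show that $Y=\{y:g(y)>0\}$.

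If $y\in Y$, then some run on $(x_T,y)$ produces $\omega$, and the remaining transcripts of that run are counted by $g(y)$. Conversely, take a tuple counted by $g(y)$. Each $\sigma_i$ has occurred together with $\omega$ in a run in which player $i$ held $y_i$. So $\sigma_i$ is compatible with $\omega$, and $p_i(y_i,\sigma_i)>0$. The transcripts in $\omega$ are also pairwise compatible and have positive factors. By Lemma~\ref{lem:rect}, the whole tuple occurs on input $(x_T,y)$. The output recorded in each $\sigma_i$ is $f(x)$, and the protocol has no error. Hence $y\in Y$.

Thus $Y$ has width $W$. The length $m$ of $y$ satisfies $m-2n\ge(k-t-1)n\ge N/3$, and $W\ge2^n$. Therefore, for large $N$,
$$\eta:=\eta(m,W)\le4K\sqrt{2N}\cdot2^{N/8-N/6}<\tfrac13~.$$
Hardness applied to $Y$ gives $|Y|\le\eta2^m$. Applied to the set of all $y$, it gives $2^m-2|Y|\le\eta2^m$. Together these imply $1\le3\eta$, a contradiction. The claim follows.

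Take $i$ and $a$ as in the claim, and let $x'=(x_T,y)$ for some $y\in Y$ with $y_i=a$. By privacy against $T\cup\{i\}$, every element of $\Sigma_i(a)$ occurs together with $\omega$ on this one input $x'$. Extend $\omega$ by the least likely of them to obtain $\omega'$.
\end{proof}

\begin{theorem}\label{thm:rand}
Let $k\le K\le2^{N/30}$. All but a $2^{-N}$ fraction of the functions $f$ have the following property. For every $1\le t<k/2$, if a $t$-private protocol for $f$ with $K$ players is $d$-random, then $d\ge t\cdot kn/8$.
\end{theorem}

\begin{proof}
Let $f$ be hard for $K$ players. Start from $T=\emptyset$ and apply Lemma~\ref{lem:step} $t$ times. This gives an input and an event, determined by the transcripts, whose probability is positive and at most $2^{-tN/8}$. Take a run in which the event occurs. It reads at most $d$ private bits, and all tapes that agree on those bits produce the same transcripts. So the event has probability at least $2^{-d}$.
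\end{proof}

\subsection{A matching protocol}

The lower bound is attained by combining the low-degree extensions of~\cite{BF,BFKR} with the parity protocol of~\cite{KM}.

\begin{proposition}\label{prop:randupper}
If $n\ge\log k$ and $1\le t<k/2$, then every function has a $t$-private, $O(t\cdot kn)$-random protocol with $O(N^3)$ helpers.
\end{proposition}

\begin{proof}
Let $\F$ be the smallest field of characteristic two with at least $2tN^2+2$ elements. Cut each input into symbols of $w=\lceil\log N\rceil$ bits, and identify the possible symbols with distinct elements of $\F$. There are $\ell=k\lceil n/w\rceil\le N$ symbols in all. By interpolation, $f$ agrees with a polynomial $F$ in these symbols of total degree at most $\ell2^w\le2N^2$.

There is one helper for each nonzero $\xi\in\F$. For each of its symbols, a player chooses a uniform polynomial of degree at most $t$ with that symbol as its constant term, and sends the value at $\xi$ to helper $\xi$. Each helper applies $F$ to the values received, and then applies the map $\psi$ of Proposition~\ref{prop:interp}. By that proposition, the parity of the resulting bits is $f(x)$. All players compute this parity by the protocol of Proposition~\ref{prop:KM}, with the input holders contributing $0$.

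In the first phase a coalition sees at most $t$ values of each polynomial chosen outside it, and these are uniform. In the second phase the distribution of its view depends only on its own bits and on $f(x)$. So the protocol is $t$-private. It uses $O(t\ell w+t^2\log N)$ random bits, which is $O(tN)$ because $w=O(n)$.
\end{proof}

\section{Private protocols with polynomial communication}\label{sec:upper}

We first divide the evaluation of $f$ among virtual servers, and then assign the servers to the $k$ players.

\subsection{Splittings}

The following notion is a form of locally random reduction~\cite{BF,BFKR}, with a bound on the degree of the queries.

\begin{definition}
A {\em splitting} of $m$ bits, with $q$ servers, length $\ell$ and degree $d$, consists of {\em queries} $Q_1(x,r),\dots,Q_q(x,r)\in\F_2^\ell$, where $x\in\F_2^m$ and $r$ is a string of uniform bits. It satisfies two conditions.
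\begin{itemize}
\item Every bit of every query is a polynomial over $\F_2$ of degree at most $d$ in $(x,r)$.
\item For every $F:\F_2^m\to\F_2$ there are functions $A_j:\F_2^\ell\to\F_2$ such that $F(x)=\sum_jA_j(Q_j(x,r))$ for all $x$ and $r$.
\end{itemize}
A set $C$ of servers is {\em blind} if the distribution of $Q_C(x,r)$ does not depend on $x$. For a splitting $\calS$, we denote by $\phi_\calS(p)$ the probability that $C$ is not blind when each server joins $C$ independently with probability $p$.
\end{definition}

Subsets of blind sets are blind, so $\phi_\calS$ is nondecreasing. The classical example is the following~\cite{BF,BFKR}.

\begin{lemma}\label{lem:curve}
For all $m,s\ge1$ there is a splitting of $m$ bits with $q<2(sm+2)$ servers, length $\ell=O(m\log(sm+2))$ and degree $1$, in which every set of at most $s$ servers is blind. It uses at most $q\ell$ random bits.
\end{lemma}

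\begin{proof}
Let $\F$ be the smallest field of characteristic two with at least $sm+2$ elements. For each nonzero $\xi\in\F$ put $Q_\xi=x+\xi r_1+\dots+\xi^sr_s$, where $r_1,\dots,r_s$ are uniform in $\F^m$. Any $s$ queries are independent and uniform. Regard $F$ as a multilinear polynomial. By Proposition~\ref{prop:interp}, $F(x)=\sum_{\xi\ne0}\psi(F(Q_\xi))$.
\end{proof}

This splitting tolerates only about a $1/m$ fraction of curious servers. To improve on it we need one with far fewer than $m$ servers.

\subsection{A splitting with few servers}

Let $m\ge2$ and $b=\lceil\log(m+2)\rceil$. For {\em pads} $\alpha,\beta_1,\dots,\beta_m\in\F_2^m$, define
\begin{equation}\label{eq:query}
u=x+\alpha~,\qquad v_i=\beta_i+u_i\alpha\quad(1\le i\le m)~.
\end{equation}
For each $x$, the map from the pads to $(u,v)$ is a bijection, so uniform pads give a uniform query. For $S\subseteq\{1,\dots,m\}$ we write $u^S=\prod_{i\in S}u_i$.

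Masked products of this kind, and their use to lower the degree in $u$, are due to Ball, Podolskii and Prior~\cite{BPP}, who also give a version in characteristic two with blocks of logarithmic size. The next two lemmas prove the form of their degree reduction that we need.

\begin{lemma}\label{lem:block}
Let $B\subseteq\{1,\dots,m\}$ have size $b$, and let $g:\F_2^m\to\F_2$. There is a function $A(u_B,v_B)$ with values in $\F_2$ and the following property. For all pads, if we substitute $v_i=\beta_i+u_i\alpha$, then the coefficient of $u^B$ in the resulting multilinear polynomial in $u_B$ is $g(\alpha)$.
\end{lemma}

\begin{proof}
Let $(\theta_i)_{i\in B}$ be a basis of $\F=\F_{2^b}$ over $\F_2$, and regard $g$ as a multilinear polynomial. Put $z=\sum_{i\in B}\theta_iu_i$. Define $A=0$ if $z=0$, and otherwise
$$A=\psi\Big(g\Big(z^{-1}\sum_{i\in B}\theta_iv_i\Big)\Big)~.$$
After the substitution, the argument of $g$ is $\alpha+z^{-1}\beta^*$, where $\beta^*=\sum_{i\in B}\theta_i\beta_i$. The coefficient of $u^B$ is the sum of $A$ over all values of $u_B$, and $z$ ranges over $\F$ as $u_B$ varies. So the coefficient is $\sum_{\xi\ne0}\psi(g(\alpha+\xi\beta^*))$. Since $\deg g\le m\le|\F|-2$, Proposition~\ref{prop:interp} shows that this equals $g(\alpha)$.
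\end{proof}

\begin{lemma}\label{lem:stage}
Let $F:\F_2^m\to\F_2$ have degree at most $D$. There is a function $A(u,v)$ such that, for all pads and with $(u,v)$ as in~\eqref{eq:query}, the function $x\mapsto F(x)+A(u,v)$ has degree at most $\max\{b,\,(1-\frac1{3b})D\}$.
\end{lemma}

\begin{proof}
For fixed pads, the degrees in $x$ and in $u$ are equal. Write
$$F(u+\alpha)=\sum_{|S|\le D}g_S(\alpha)\,u^S~.$$
For each $S$ with $b\le|S|\le D$ we construct a function $P_S(u,v)$ such that, for all pads, $P_S+g_S(\alpha)u^S$ has degree at most $(1-\frac1{3b})|S|$ in $u$. The sum of these functions is the required $A$.

Let $e$ be the largest odd integer with $eb\le|S|$. Partition $S$ into blocks $B_1,\dots,B_e$ of size $b$ and a remainder $S_0$. Let $A_j$ be the function given by Lemma~\ref{lem:block} for $B_j$ and $g_S$. For $J\subseteq\{1,\dots,e\}$ put
$$P_{S,J}=u^{S_0}\prod_{j\in J}A_j\prod_{j\notin J}(A_j+u^{B_j})~,\qquad\text{and let}\qquad P_S=\sum_{|J|>e/2}P_{S,J}~.$$
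The sum of $P_{S,J}$ over all $J$ is $u^S$.

Fix the pads. The factor with index $j$ then depends only on $u_{B_j}$, so its degree is at most $b$. If $g_S(\alpha)=0$, each $A_j$ has degree less than $b$, and every term of $P_S$ has at least $(e+1)/2$ such factors. If $g_S(\alpha)=1$, each $A_j+u^{B_j}$ has degree less than $b$, and every term of $P_S+u^S=\sum_{|J|<e/2}P_{S,J}$ has at least $(e+1)/2$ such factors. In both cases $P_S+g_S(\alpha)u^S$ has degree at most $|S|-(e+1)/2$. Finally, $(e+1)/2\ge(e+2)/3>|S|/(3b)$.
\end{proof}

In~\cite{BPP} one party carries out all the stages. Each stage must then hide the pads of the earlier ones, and the lengths multiply. If each stage has its own server, that server may see the earlier pads, and the lengths add.

\begin{lemma}\label{lem:base}
There is a splitting of $m$ bits with $q(m)=O(\log^2m)$ servers, length $\ell(m)=O(m^2\log^2m)$ and degree $2$, in which every single server is blind. It uses at most $\ell(m)$ random bits.
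\end{lemma}

\begin{proof}
Let $J=\lceil3b\ln m\rceil$, and choose independent uniform pads for $J$ stages. For $j\le J$, server $j$ receives the pads of stages $1,\dots,j-1$, together with the pair $(u^{(j)},v^{(j)})$ formed by~\eqref{eq:query} from $x$ and the pads of stage $j$.

Put $F_0=F$. The function $F_{j-1}$ will be determined by the pads of the first $j-1$ stages, so server $j$ knows it. This server answers with $A(u^{(j)},v^{(j)})$, where $A$ is given by Lemma~\ref{lem:stage} for $F_{j-1}$. We define $F_j(x)=F_{j-1}(x)+A(u^{(j)},v^{(j)})$, as a function of $x$ for fixed pads. The degree of $F_J$ is at most $\max\{b,\,m(1-\frac1{3b})^J\}=b$.

Let $\F$ be the smallest field of characteristic two with at least $b+2$ elements, and let $r_0$ be uniform in $\F^m$. For each nonzero $\xi\in\F$, a further server receives all the pads and $x+\xi r_0$, and answers with $\psi(F_J(x+\xi r_0))$. By Proposition~\ref{prop:interp} these answers sum to $F_J(x)$. So all the answers together sum to $F(x)$.

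Each query is uniform for every $x$, and has degree at most $2$. Appending zeros gives all queries the same length. The number of random bits equals the length of the longest query.
\end{proof}

\subsection{Amplifying privacy}

We use two operations. The first increases the number of servers quickly, but has little effect on the length. It follows the passage from $q$ servers to $q^s$ servers used for $s$-private information retrieval by Barkol, Ishai and Weinreb~\cite{BIW}.

\begin{lemma}\label{lem:tree}
For every $s\ge1$ there is a splitting of $m$ bits with $q(m)^s$ servers, length $s\ell(m)$ and degree $2$, in which every set of at most $s$ servers is blind. It uses at most $q(m)^s\,s\ell(m)$ random bits.
\end{lemma}

\begin{proof}
The case $s=1$ is Lemma~\ref{lem:base}, whose queries we denote $Q_j$. Let $Q'_{j'}$ be the queries for $s-1$. Choose a uniform $y\in\F_2^m$ and put $z=x+y$. Server $(j,j')$ receives
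$$\big(Q_j(y,r),\ Q'_{j'}(z,r_j)\big)~,$$
where $r$ and the strings $r_j$ are independent. The servers with a given $j$ form a {\em group}.

For fixed $z$, split the function $y\mapsto F(y+z)$ as $\sum_jA_j^z(Q_j(y,r))$. For each $j$ and each value $a$ of $Q_j$, split the function $z\mapsto A_j^z(a)$ using the queries $Q'$. The resulting answers sum to $F(x)$.

Let $C$ contain at most $s$ servers. Suppose that $C$ lies in one group $j$. The string $z$ is uniform, and conditioned on $z$ the query $Q_j(y,r)$ has a fixed distribution. So the distribution of $(Q_j(y,r),z,r_j)$ does not depend on $x$, and $C$ is blind. Otherwise every group contains at most $s-1$ servers of $C$. Conditioned on $(y,r)$, the second components of their queries are then independent across groups and have fixed distributions. The first components are functions of $(y,r)$, so $C$ is again blind.

The step uses at most $m+\ell(m)\le2\ell(m)$ random bits in addition to the strings $r_j$. The stated bounds follow by induction.
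\end{proof}

The second operation replaces each server by a whole splitting, in the manner of player emulation~\cite{Bracha,HM,CDI}. Let $\calS$ have length $\ell$, and let $\calS'$ be a splitting of $\ell$ bits. In the {\em nested} splitting $\calS\circ\calS'$, server $(j,j')$ receives $Q'_{j'}(Q_j(x,r),r_j)$, where the $r_j$ are independent.

\begin{lemma}\label{lem:nest}
$\calS\circ\calS'$ is a splitting. Its length is that of $\calS'$, the numbers of servers multiply, and the degrees multiply. Moreover $\phi_{\calS\circ\calS'}(p)\le\phi_\calS(\phi_{\calS'}(p))$.
\end{lemma}

\begin{proof}
To obtain the answers, split each function $A_j$ of $\calS$ by $\calS'$. For a set $C$ of servers, let $C^*$ be the set of those $j$ for which $\{j':(j,j')\in C\}$ is not blind in $\calS'$. Conditioned on all the queries of $\calS$, the distribution of the queries of $C$ depends only on $Q_{C^*}$. So $C$ is blind whenever $C^*$ is blind in $\calS$. For a random $C$, each $j$ belongs to $C^*$ independently with probability $\phi_{\calS'}(p)$.
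\end{proof}

Nesting the splitting of Lemma~\ref{lem:tree} roughly squares the length, so we can afford only a constant number of layers. The next lemma shows that this is enough.

\begin{lemma}\label{lem:assign}
Fix $0<\epsilon\le1$. Let $N$ be large enough in terms of $\epsilon$, and let $t\le k/2^{(\log N)^\epsilon}$. There are a splitting of $N$ bits and an assignment of its servers to the $k$ players, such that the servers assigned to any $t$ players form a blind set. The degree is at most $4/\epsilon$. The number of servers, the length, and the number of random bits are $N^{O(1/\epsilon)}$.
\end{lemma}

\begin{proof}
Put $\nu=\log N$, $\kappa=3\log\nu$ and $h=\lceil\log(1/\epsilon)\rceil+1$, so that $2/\epsilon\le2^h\le4/\epsilon$. Define
$$L_h=\nu^\epsilon~,\qquad L_{j-1}=\min\Big\{\frac{L_j^2}{4\kappa},\ 2\nu\Big\}~,\qquad s_j=\Big\lfloor\frac{L_j}{2\kappa}\Big\rfloor\qquad(1\le j\le h)~.$$
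For large $N$ we have $4\kappa\le L_h\le\dots\le L_0\le2\nu$, and so $1\le s_j\le\nu$. Also $L_0=2\nu$, because $4\kappa\,(\nu^\epsilon/4\kappa)^{2^h}\ge\nu^{2-o(1)}$.

Let $\calS_0$ be the splitting of $N$ bits from Lemma~\ref{lem:curve} with $s=k$. It has at most $3kN$ servers and length $m_0=O(N\log N)$. For $j=1,\dots,h$, let $\calS_j$ be the splitting of $m_{j-1}$ bits from Lemma~\ref{lem:tree} with $s=s_j$, and let $m_j$ be its length. By induction, $m_j\le N^{2^j+o(1)}$. Hence $q(m_{j-1})\le\nu^3=2^\kappa$ for large $N$, and $\calS_j$ has at most $2^{\kappa s_j}\le2^{L_j/2}\le N$ servers.

A set that is not blind in $\calS_j$ has at least $s_j+1$ elements. Therefore
$$\phi_{\calS_j}(2^{-L_j})\le\big(2^{L_j/2}\cdot2^{-L_j}\big)^{s_j+1}\le2^{-L_j^2/(4\kappa)}\le2^{-L_{j-1}}~.$$
For the outermost layer,
$$\phi_{\calS_0}(2^{-L_0})\le\binom{3kN}{k+1}N^{-2(k+1)}\le\Big(\frac{9}{N}\Big)^{k+1}<2^{-k}~.$$
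Let $\calS=\calS_0\circ(\calS_1\circ(\cdots\circ\calS_h))$. By Lemma~\ref{lem:nest} and monotonicity, $\phi_\calS(p)<2^{-k}$ for all $p\le2^{-L_h}$.

Assign each server of $\calS$ to an independent uniform player. A fixed set of at most $t$ players receives each server independently with probability at most $t/k\le2^{-L_h}$. Its servers therefore fail to be blind with probability less than $2^{-k}$. There are at most $2^k$ sets of players, so some assignment is good for all of them.

The splitting $\calS$ has degree $2^h$, at most $3kN^{h+1}$ servers, and length $m_h$. It is built from $N^{O(h)}$ copies of $\calS_0,\dots,\calS_h$, each of which uses $N^{O(2^h)}$ random bits.
\end{proof}

\subsection{The protocol}

It remains to deliver the queries. Since they have constant degree, this takes two rounds with the standard technique of~\cite{Shamir,BGW}.

\begin{theorem}\label{thm:upper}
Fix $0<\epsilon\le1$. Let $N=kn$ be large enough in terms of $\epsilon$, and let $1\le t\le k/2^{(\log N)^\epsilon}$. Every function $f:(\{0,1\}^n)^k\to\{0,1\}$ has a three-round, $t$-private protocol with no error and no helpers, whose communication and number of random bits are $N^{O(1/\epsilon)}$.
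\end{theorem}

\begin{proof}
Fix the splitting and the assignment of Lemma~\ref{lem:assign}, and let $A_j$ be the answer functions for $f$. The degree $d$ of the splitting is constant, so $dt<k$ for large $N$. Take the smallest field of characteristic two with more than $k$ elements, and give the players distinct nonzero points. To {\em share} a value with degree $D$ is to choose a uniform polynomial of degree at most $D$ with that constant term, and to send each player the value at its point.

\begin{enumerate}
\item Player $i$ chooses a uniform string $r^{(i)}$; the random string of the splitting will be $r=\sum_ir^{(i)}$. It shares each bit of $x_i$ and of $r^{(i)}$ with degree $t$. For each bit of each query, it shares $0$ with degree $dt$. It also chooses uniform bits $z_{i1},\dots,z_{ik}$ subject to their sum being $0$, and sends $z_{il}$ to player $l$.
\item Each player adds its shares of the strings $r^{(i)}$ to obtain shares of $r$. For each bit of each query $Q_j$, it evaluates the polynomial defining that bit on its shares of $(x,r)$, adds the $k$ corresponding shares of $0$, and sends the result to the player to whom server $j$ is assigned.
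\item Player $l$ recovers the queries of its servers by interpolation. It sends to all players the sum of $z_l=\sum_iz_{il}$ and the answers $A_j(Q_j)$ of its servers. Every player outputs the sum of these $k$ bits.
\end{enumerate}

The values sent for a query bit lie on a polynomial of degree at most $dt<k$ whose constant term is that bit. So the queries are recovered correctly. As $\sum_lz_l=0$, the output is $f(x)$. The cost is $O(k^2\log k)$ bits for each bit of $x$, of $r$ and of the queries, which is $N^{O(1/\epsilon)}$ in total.

For privacy, let $|T|\le t$, and let $C$ be the set of servers assigned to $T$. We generate the view of $T$, round by round, from $x_T$ and $f(x)$.

In the first round, the messages that $T$ receives from other players are uniform, whatever the values of the other inputs and of the other strings $r^{(i)}$. In particular, $r$ is still uniform conditioned on the view of $T$ at this point. Since $C$ is blind, $Q_C(x,r)$ can then be sampled without knowing $x$.

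In the second round, $T$ obtains one polynomial for each bit of $Q_C$. This polynomial contains a fresh sharing of $0$ chosen by a player outside $T$. Condition on $x$, on $r$, and on the first-round view. The polynomial is then uniform among those of degree at most $dt$ that have the query bit as constant term, and that take at the points of $T$ the values which $T$ itself computed. These polynomials are conditionally independent. So they can be sampled from $Q_C$ and the first-round view.

Finally, conditioned on all the queries and on the view so far, the bits $(z_l)_{l\notin T}$ are uniform subject to their sum. The third-round bits of the players outside $T$ are therefore uniform subject to all $k$ bits summing to $f(x)$. This completes the simulation.
\end{proof}

\section{Conclusions and open problems}\label{sec:concl}

Without privacy, the worst-case communication complexity of a Boolean function in the peer-to-peer setting is $\Theta(kn)$. We have shown that privacy against $t$ players raises it to $\Omega(t\cdot kn)$, and that it remains polynomial for thresholds up to $k/2^{(\log kn)^\epsilon}$. For $n\ge\log k$ and with polynomially many helpers, the worst-case randomness complexity is $\Theta(t\cdot kn)$.

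Three questions remain. First, is the communication polynomial at a linear threshold? In our construction each layer doubles the exponent, and a constant number of layers does not tolerate a constant fraction of curious players. Second, is a superlinear cost necessary when $t$ is constant? Our argument shows that many players must each exchange a linear number of bits, but it does not force any one player to exchange more. Third, can Theorem~\ref{thm:comm} be proved for an explicit function? By~\eqref{eq:DIK}, doing so for $t=\lfloor k/4\rfloor$, with $n$ a large power of $k$, would give a superlinear lower bound on the size of circuits of polylogarithmic depth.

\appendix
\section{Background}

We use Hoeffding's inequality in the following form: a sum of at most $M$ independent uniform signs exceeds $a>0$ in absolute value with probability at most $2\exp(-a^2/(2M))$.

\begin{proposition}[Warren~\cite{Warren}; see also~\cite{Alon}]\label{prop:warren}
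Let $P_1,\dots,P_M$ be real polynomials in $v$ variables, of degree at most $D$, where $D\ge1$. As $w$ ranges over $\mathbb R^v$, the vector of signs of $P_1(w),\dots,P_M(w)$ takes at most $(8eDM)^v$ values in $\{-,0,+\}^M$.
\end{proposition}

\begin{proposition}[Kushilevitz and Mansour~\cite{KM}]\label{prop:KM}
For $1\le t<K/2$, the parity of $K$ bits, one held by each of $K$ players, has a $t$-private protocol with no error that uses $O(t^2\log K)$ random bits.
\end{proposition}

\begin{proposition}\label{prop:interp}
Let $\F$ be a finite field of characteristic two, and fix an $\F_2$-linear map $\psi:\F\to\F_2$ with $\psi(1)=1$. If $P\in\F[Z]$ has degree at most $|\F|-2$ and $P(0)\in\F_2$, then
$$P(0)=\sum_{\xi\ne0}\psi(P(\xi))~.$$
\end{proposition}

\begin{proof}
The multiplicative group of $\F$ is cyclic of odd order $|\F|-1$. So $\sum_{\xi\ne0}\xi^j$ equals $1$ for $j=0$, and equals $0$ for $1\le j\le|\F|-2$. Hence $\sum_{\xi\ne0}P(\xi)=P(0)$, and we apply $\psi$ to both sides.
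\end{proof}

\end{document}
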